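\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{rmk*}{Remark}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\F{\mathbb{F}}\def\HH{\mathbb{H}}
\def\Qb{\overline{\Q}}\def\Fb{\overline{\F}}\def\Zb{\overline{\Z}}
\def\O{\mathcal{O}}\def\A{\mathcal{A}}\def\X{\mathfrak{X}}
\def\bG{\mathbf{G}}\def\bP{\mathbf{P}}\def\bM{\mathbf{M}}\def\bH{\mathbf{H}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
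\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{A height bound in the Stolz--Teichner program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Field theories of dimension one and two are expected to model K-theory and elliptic cohomology, and one might hope that dimension $d$ gives an integral cohomology theory of chromatic height $d$. We show that, among theories of finite type over $\Z$, this pattern stops at $d=2$. A sheaf of $\mathbb{E}_\infty$-rings with an oriented $\bP$-divisible group, on a stack of finite type, has height at most two at a set of primes of positive density. If it has power operations, the bound holds at all but finitely many primes, and at every prime when the generic fiber is geometrically connected. At height two, we show that the curves which can occur are governed by elliptic curves or by abelian surfaces with quaternionic multiplication. The proofs use the Langlands correspondence over function fields and $p$-adic Hodge theory.
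\end{abstract}
\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

Complex K-theory and topological modular forms are integral theories: each is a single object which has chromatic height one, respectively two, at every prime. The Stolz--Teichner program \cite{ST} proposes that their cocycles are supersymmetric field theories of dimension one and two. Barthel, Berwick-Evans and Stapleton \cite{BBS} showed that much of the structure behind this proposal exists in every dimension~$d$. Field theories on $d$-dimensional tori have characters indexed by commuting $d$-tuples in a finite group, they have power operations, and the formulas resemble those for Morava E-theory of height~$d$. Is there, for $d\ge 3$, an integral cohomology theory of height $d$ for these field theories to describe?

This paper gives a negative answer for theories of finite type over $\Z$. We first show that the character theory alone is incompatible with having height three or more at almost every prime. We then show that power operations exclude such heights one prime at a time. Lastly, we determine what can happen over a curve at height two. Here is a rough statement of the first two results.

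\begin{thm*}
No cohomology theory of finite type over $\Z$ with the character theory of a field theory has chromatic height greater than two at almost all primes. If such a theory has power operations, then its height is at most two at almost all primes.
\end{thm*}

It is classical that the formal group of a one-dimensional algebraic group has height at most two or infinite height. This limits the theories that can be built from such groups; see the introduction of \cite{LMN}. That argument does not apply to $p$-divisible groups, which exist in dimension one and every height. Behrens and Lawson \cite{BL} used them to construct topological automorphic forms of all heights. Those theories are $p$-complete, for a prime $p$ that splits in an imaginary quadratic field. To our knowledge, it was not known whether some other construction could produce an integral theory.

\subsection*{Tempered theories of finite type}

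For a finite abelian group $B$, the moduli stack of $d$-tori with a $B$-bundle used in \cite{BBS} lies over the moduli stack of tori, with fiber $\Hom(\Z^d,B)$. The integral form of this structure is Lurie's tempered cohomology \cite{Lur}, in which the coefficient ring for $B$ is the ring of functions on $\Hom(B^\vee,\bG)$ for a $\bP$-divisible group $\bG$ of height $d$. Tempered cohomology is represented by a global spectrum \cite{GLP}. We take it as our definition of a theory with $d$-dimensional characters.

\begin{defn}
A \emph{tempered theory of finite type and rank $d$} is a pair $(\X,\bG)$. Here $\X$ is a nonconnective spectral Deligne--Mumford stack whose underlying classical stack $X$ is separated and of finite type over $\Z$, and $\bG$ is an oriented $\bP$-divisible group of height $d$ over $\X$ \cite[\S2.6]{Lur}. Its \emph{chromatic height} $\hgt_p(\X)$ at $p$ is the supremum of those $n$ for which $L_{K(n)}\O_\X(U)\ne0$ for some affine \'etale $U$.
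\end{defn}

K-theory and topological modular forms are examples of rank one and two. So is any $\mathbb{E}_\infty$-ring with finitely generated $\pi_0$ and an oriented $\bP$-divisible group of constant height. We do not assume evenness, Landweber exactness, smoothness, properness, or any relation between $d$ and the dimension of~$X$.

\begin{thma}[Theorem~\ref{thm:A}]
Let $(\X,\bG)$ be a tempered theory of finite type and rank $d$. There is a set of primes $\Sigma$ of positive density, depending only on $X$ and $d$, such that $\hgt_\ell(\X)\le2$ for all $\ell\in\Sigma$.
\end{thma}

A point of height at least three forces the Tate module of $\bG$ to have a constituent that is not self-dual, even up to twist. We reduce this local system modulo a fixed auxiliary prime. By theorems of Lafforgue and Deligne, its projective Frobenius traces generate one of finitely many number fields, and this field has no real place. A positive proportion of primes $\ell$ admit no embedding of any of these fields into $\Q_\ell$.

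\subsection*{The constraint imposed by power operations}

The operations of \cite{BBS} come from a \emph{cooperation}, a map of moduli stacks which replaces a torus by a finite cover. Grady and Pavlov \cite{GP} developed such operations for extended field theories. The counterpart for a $p$-divisible group is a rule that divides by a subgroup of order $p$ and lifts Frobenius. We call this a \emph{power cooperation at $p$} (Definition~\ref{def:coop}). The moduli stack of elliptic curves has one. For affine $X$, we show that one exists whenever the equivariant coefficient rings form a global power functor, and so whenever tempered cohomology is ultra-commutative (Proposition~\ref{prop:norms}). For non-affine $X$ we take the cooperation as the meaning of having power operations.

Call $X$ \emph{balanced at $p$} if each connected component of $X_{\Qb}$ that has an integral point at one place of $\Qb$ over $p$ has an integral point at every such place. Any $X$ is balanced at all but finitely many primes, since an algebraic point is integral away from finitely many primes. If the components of $X_\Q$ are geometrically connected, then $X$ is balanced at every prime, by Galois conjugation.

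\begin{thmb}[Theorem~\ref{thm:B}]
Let $(\X,\bG)$ be a tempered theory of finite type which is balanced at $p$ and has a power cooperation at $p$. Then $\hgt_p(\X)\le2$.
\end{thmb}

At height $n$, the Tate module has a constituent of some rank $h\ge n$ which is pure of weight $1/h$ or $2/h$. Iterating the cooperation leads to an algebraic point where a Hecke character splits off, and the weight of a Hecke character is an integer.

\subsection*{Comparison with elliptic cohomology}

At height two the same hypotheses recover the known examples, namely modular curves and the Shimura curves studied by Hill and Lawson \cite{HL}.

\begin{thmc}[Theorem~\ref{thm:C}]
In Theorem~B, suppose that $d=2$ and that $X$ is a scheme with $\dim X_\Q=1$. Let $Z$ be the normalization of a component of $X_{\Qb}$ through a Lubin--Tate point of height two; such a component exists if $\hgt_p(\X)=2$. Then $Z$ has a finite \'etale cover, defined over a number field, on which the rational $p$-adic Tate module $V$ of $\bG$ has one of two forms. Either $V$ is the Tate module of a non-isotrivial elliptic curve, or $V\oplus V$ is that of a non-isotrivial abelian surface with quaternionic multiplication.
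\end{thmc}

\begin{rmk*}
We do not prove that field theories give rise to a tempered theory of finite type. That is the hypothesis, modeled on the cases $d=1,2$, and our results say that it cannot hold with height $d\ge3$. They do not restrict $p$-complete theories such as Morava E-theory. The Fontaine--Mazur conjecture and Hodge symmetry suggest that Theorem~B holds without the cooperation, but we have not proved this.
\end{rmk*}

Several ingredients have precedents. The dictionary between power operations and isogenies goes back to Ando \cite{And}; see also \cite{AHS,Rez}. Balderrama, Davies and Linskens have announced geometric norms on equivariant TMF built from isogenies \cite{BDL}, which is the direction opposite to Proposition~\ref{prop:norms}. Companions are used to compare different primes by de Jong and Esnault \cite{dJE}, and Frobenius trace fields of local systems from characteristic zero are studied by Krishnamoorthy and Lam \cite{KrL}. The fixed point in \S\ref{sec:lift} is a version of the Serre--Tate canonical lift. The use of a rank one Hodge--Tate operator follows Serre \cite{Se2}. Margulis' commensurator theorem was applied to \'etale correspondences of curves by Mochizuki \cite{Moc}; see also \cite{Kr}.

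\subsection*{Notation and conventions}

A \emph{stack} is a separated Deligne--Mumford stack of finite type over $\Z$. All $p$-divisible groups have constant height. Such a group $G$ is \emph{one-dimensional} if it has dimension one at every point of characteristic $p$. We write $T$ for its Tate module and $V=T[1/p]$, a lisse sheaf on $X[1/p]$. A \emph{constituent} is an irreducible subquotient. The \emph{geometric monodromy} of a sheaf on a variety is the image of the geometric fundamental group. For each $p$ we fix an embedding $\iota\colon\Qb\to\Qb_p\subset\C_p$. The results from arithmetic geometry that we use are stated in Appendix~\ref{app}.

\tableofcontents

\section{From cohomology theories to \texorpdfstring{$p$}{p}-divisible groups}

In this section we extract the algebraic data used in the rest of the paper. Chromatic height gives a family of deformations, and power operations give a correspondence. No homotopy theory is needed afterwards.

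\subsection{Lubin--Tate points}

\begin{defn}
Let $G$ be a $p$-divisible group over a stack $X$. A \emph{Lubin--Tate point of height $n$} is a map
\[
f\colon\Spec\Lambda\to X,\qquad \Lambda=W(k)[[u_1,\dots,u_{n-1}]],
\]
with $k$ algebraically closed of characteristic $p$, such that the connected part of $f^*G$ is the universal deformation of a one-dimensional formal group of height $n$ over $k$.
\end{defn}

\begin{lem}\label{lem:top}
Let $(\X,\bG)$ be a tempered theory of finite type, and let $G$ be the $p$-divisible group over $X$ underlying the $p$-primary part of $\bG$. Then $G$ is one-dimensional. If $n\ge1$ and $L_{K(n)}\O_\X(U)\ne0$ for some affine \'etale $U$, then $G$ has a Lubin--Tate point of height $n$.
\end{lem}

\begin{proof}
Put $R=\O_\X(U)$. Orientations are stable under base change, and over a $p$-complete ring an orientation identifies the identity component with the Quillen formal group \cite[\S2.5]{Lur}. Let $x\in\Spec\pi_0R$ have characteristic $p$. Since $p$ is not a unit in the localization $R_x$, the $p$-completion of $R_x$ is nonzero. So $G$ has dimension one at some generization of $x$ in characteristic $p$. The dimension is locally constant on $U_{\F_p}$, so it is one at $x$.

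By the chromatic Nullstellensatz \cite[Theorem~D]{BSY}, a nonzero $K(n)$-local $\mathbb{E}_\infty$-ring maps to a Lubin--Tate theory $E_n(k)$ with $k$ algebraically closed. The Quillen formal group over $\pi_0E_n(k)=\Lambda$ is the universal deformation. Hence $\pi_0R\to\Lambda$ is a Lubin--Tate point.
\end{proof}

\subsection{Power cooperations}

\begin{defn}\label{def:coop}
A \emph{power cooperation} on a $p$-divisible group $G$ over $X$ consists of a closed substack $Y\subset G[p]$ with projection $\pi\colon Y\to X$, a map $\varphi\colon Y\to X$, and a homomorphism $\psi\colon\pi^*G\to\varphi^*G$, subject to two conditions.
\begin{enumerate}
\item[(P1)] The generic fiber $Y_\Q$ is the complement of the zero section. At each of its geometric points $(y,a)$, the kernel of $\psi$ is generated by $a$.
\item[(P2)] $Y$ contains the zero section over $X_{\F_p}$, and the restriction of $\varphi$ to it is isomorphic to the absolute Frobenius of $X_{\F_p}$.
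\end{enumerate}
A tempered theory has a power cooperation at $p$ if its underlying $p$-divisible group has one.
\end{defn}

By (P1), $\psi$ induces an isomorphism $\pi^*V\cong\varphi^*V$ over $Y_\Q$, under which $\pi^*T$ has index $p$ in $\varphi^*T$.

\begin{ex}
For $\mu_{p^\infty}$ over $\Z$, take $Y=\Spec\Z[\zeta_p]$ and $\psi=p$. For the universal elliptic curve, let $Y$ classify points $a$ of exact order $p$ in the sense of Drinfeld \cite{KM}, and put $\varphi(E,a)=E/\langle a\rangle$. In characteristic $p$ the point $a=0$ generates the kernel of Frobenius, which gives (P2).
\end{ex}

Recall from \cite[\S5.1]{Sch} that a global power functor $\A$ has restrictions, transfers and power operations $P^m\colon\A(B)\to\A(\Sigma_m\wr B)$, and that the equivariant homotopy groups of an ultra-commutative ring spectrum form one. We only use finite groups.

\begin{prop}\label{prop:norms}
Let $G$ be a $p$-divisible group over $X=\Spec A$. Suppose that the functor $B\mapsto\O(\Hom(B^\vee,G))$ on finite abelian $p$-groups is the restriction of a global power functor $\A$. Then $G$ has a power cooperation.
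\end{prop}

\begin{proof}
Put $t_B=\tr_1^B(1)\in\A(B)$ and $t=t_{C_p}$. Restricting $P^p$ along $C_p\times B\to\Sigma_p\wr B$ gives a multiplicative map
\[
N_B\colon\A(B)\to\A(C_p\times B)=\A(C_p)\otimes_A\A(B)
\]
which is natural in $B$ and restricts on $B$ to the $p$th power. By the additivity axiom and the double coset formula, $N_B$ is additive modulo transfers from $B$. Restriction to $B$ is surjective, so by Frobenius reciprocity these transfers form the ideal generated by $t$.

Let $Y=\Spec\A(C_p)/(t)$. The ring map induced by $N_1$ defines $\varphi$. The ring maps induced by the $N_B$ define maps $\pi^*\Hom(B^\vee,G)\to\varphi^*\Hom(B^\vee,G)$. These are natural in $B$, so they respect products and the group law, and they assemble into a homomorphism $\psi$. As $t$ restricts to $p$, the zero section meets $Y$ in $\Spec A/p$. There $\varphi$ is given by the $p$th power, which proves (P2).

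The element $t_B$ annihilates the augmentation ideal and has augmentation $|B|$. In characteristic zero it is therefore equal to $|B|$ on the zero section and to $0$ on the complement. This identifies $Y_\Q$. More generally, let $b\colon B^\vee\to G$ be a geometric point of characteristic zero, and let $J\subset B$ be dual to the image of $b$. The class of a finite $B$-set $M$ takes the value $|M^J|$ at $b$. Indeed, we may restrict to $J$. The class of $J/J'$ is inflated from $t_{J/J'}$, and so it vanishes at $b$ unless $J'=J$.

Now let $B$ be cyclic of order $p^m$, and let $(a,b)$ be a geometric point of $G[p]\times_XG[p^m]$ of characteristic zero with $a\ne0$. By the transfer axiom, $N_B(t_B)$ is the class of the set $B^p$, on which $C_p$ permutes coordinates and $B$ acts diagonally by translation. Hence
\[
t_B(\psi(b))=N_B(t_B)(a,b)=|(B^p)^J|,
\]
where $J\subset C_p\times B$ is dual to $\langle a,b\rangle$. The group $J$ surjects onto $C_p$. If $J\cap B\ne1$, it has no fixed points, because $B$ acts freely. If $J\cap B=1$, it is the graph of a homomorphism $C_p\to B$, and it has fixed points. So $\psi(b)=0$ if and only if $|J|=p$, that is, if and only if $b\in\langle a\rangle$. This proves (P1).
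\end{proof}

\section{Monodromy and Frobenius trace fields}

In this section we prove Theorem~A. Fix a stack $X$ and an \'etale cover $U=\Spec A\to X$. For each irreducible component of $U_{\Qb}$, choose a projective resolution of singularities $Z$. We call these finitely many smooth varieties the \emph{branches} of $X$. They are defined over a number field $K\subset\Qb$, which we enlarge when convenient.

\subsection{The monodromy of a Lubin--Tate point}

Let $f$ be a Lubin--Tate point of height $n\ge2$. It lifts to $U$, because $\Lambda$ is strictly henselian. Put $K_0=W(k)[1/p]$, and choose an algebraic closure $\overline{F}$ of $\Frac\Lambda$ together with an embedding $\Qb_p\subset\overline{F}$. Then $\iota$ embeds $\Qb$ in $\overline{F}$. The generic point of $f$ lifts to a point $z\in Z(F)$ of some branch $Z$, where $F\supset K$ is a finite extension of $\Frac\Lambda$. We say that $Z$ \emph{passes through} $f$.

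\begin{lem}\label{lem:mono}
The following hold, and continue to hold after any finite extension of $F$.
\begin{enumerate}
\item The representation $V_z$ of $\Gal_F$ has an $n$-dimensional subrepresentation $V^\circ$ with trivial quotient.
\item There is a closed subgroup $H\subset\Gal(\overline{F}/F\Qb)$ whose image in $\GL(V^\circ)$ is an open subgroup of $\SL_n(\Z_p)$.
\item The image of $\Gal_F$ in $\Gal_K$ contains an open subgroup of the inertia group at~$\iota$.
\end{enumerate}
\end{lem}

Note that $H$ maps to the geometric fundamental group of $Z$.

\begin{proof}
Part (1) is the connected-\'etale sequence over $\Lambda$, whose \'etale part is constant. Part (3) holds because $K_0$ is absolutely unramified and algebraically closed in $\Frac\Lambda$.

For (2), let $S=\Spec\Lambda[1/p]$. The ring of Drinfeld level $p^m$ structures on the universal deformation is regular local, hence a domain \cite[Proposition~4.3]{Dr}. So $\pi_1(S)\to\GL_n(\Z_p)$ is surjective. The Lubin--Tate group of the unramified extension of $\Q_p$ of degree $n$ defines a point of $S(K_0)$, at which Galois acts through an abelian group. This point splits $\pi_1(S)\to\Gal_{K_0}$. Thus the image of $\pi_1(S_{\overline{K}_0})$ is a normal subgroup of $\GL_n(\Z_p)$ with abelian quotient, and so it contains an open subgroup of $\SL_n(\Z_p)$. Since $S_{\overline{K}_0}$ is normal, the image of $\Gal(\overline{F}/F\overline{K}_0)$ has finite index in it. Let $H$ be the preimage of $\SL_n(\Z_p)$ in the latter Galois group.
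\end{proof}

\subsection{A set of primes of positive density}

Together with Lemma~\ref{lem:top}, the next result gives Theorem~A.

\begin{thm}\label{thm:A}
Let $X$ be a stack and $d\ge1$. There is a set of primes $\Sigma$ of positive density such that, for $\ell\in\Sigma$, no $\ell$-divisible group of height at most $d$ over $X$ has a Lubin--Tate point of height $n\ge3$.
\end{thm}

\begin{proof}
We first construct $\Sigma$. For each branch $Z$ of positive dimension, choose a smooth curve $C_Z\to Z$ which is surjective on geometric fundamental groups. A general linear section will do, by the Lefschetz theorem \cite[II.1.2]{GM}. Enlarge $K$ so that these curves are defined over it. Choose a prime $\mathfrak{q}$ of $K$, of residue characteristic $q$, at which they all have good reduction in the sense of Proposition~\ref{a:spec}. Let $\kappa$ be the extension of degree $d!$ of the residue field. Reduction gives finitely many curves $C$ over $\kappa$.

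Let $\ell\ne q$, and let $W$ be an irreducible tame lisse $\Qb_\ell$-sheaf of rank $h\le d$ on one of these curves. For a closed point $x$, put
\[
t_W(x)=\frac{\tr(\Fr_x\mid W)^h}{\det(\Fr_x\mid W)},
\]
and let $E(W)$ be the field generated by all $t_W(x)$ and $t_{W^\vee}(x)$. These quantities do not change when $W$ is twisted by a character of the ground field, so we may compute them on a twist with determinant of finite order. By Theorem~\ref{a:laf}, $E(W)$ is then a number field, and every complex embedding sends $t_W(x)$ and $t_{W^\vee}(x)$ to complex conjugate numbers. Therefore
\begin{equation}\label{eq:real}
\text{if $E(W)$ has a real embedding, then } t_W=t_{W^\vee}.
\end{equation}

Fix a prime $\ell_0\ne q$. By Theorem~\ref{a:laf} again, the twist of $W$ has an irreducible tame $\ell_0$-adic companion, with an isomorphic field $E$, and there are finitely many such companions up to twist. So the fields $E(W)$ fall into finitely many isomorphism classes as $C$, $\ell$ and $W$ vary. Let $M\subset\C$ be a Galois number field containing a copy of each. Define $\Sigma$ to be the set of primes $\ell\ne q$ that are unramified in $M$ and whose Frobenius is conjugate to complex conjugation. It has positive density by Chebotarev's theorem. If $\ell\in\Sigma$ and $E(W)$ embeds in $\Q_\ell$, then Frobenius has a fixed point on $\Hom(E(W),M)$. Hence so does complex conjugation, and $E(W)$ has a real embedding.

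Now let $\ell\in\Sigma$, and suppose that an $\ell$-divisible group of height at most $d$ has a Lubin--Tate point of height $n\ge3$. Take $Z$, $V^\circ$ and $H$ as in Lemma~\ref{lem:mono}. The branch $Z$ has positive dimension, as its geometric monodromy is nontrivial. By Proposition~\ref{a:spec}, the restriction of $V$ to the reduction of $C_Z$ at $\mathfrak{q}$ is tame and has the same geometric monodromy as $V$ has on $Z$. In particular this monodromy contains the image of $H$.

The semisimplification of this restriction is geometrically semisimple. It has at most $d$ geometric isotypic components, which Frobenius permutes, so each of them is a $\Q_\ell$-sheaf on the curve $C$ over $\kappa$. Let $W$ be the component in which $V^\circ$ occurs as an $H$-constituent, and let $h$ be its rank. The $H$-module $V^\circ$ is absolutely irreducible, is defined over $\Q_\ell$, and occurs only once in $V$. It follows that $W\otimes\Qb_\ell$ is geometrically irreducible.

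Since $W$ has coefficients in $\Q_\ell$, we have $E(W)\subset\Q_\ell$. So $t_W=t_{W^\vee}$ by \eqref{eq:real}. Frobenius elements are dense, so the identity $\tr(g)^h/\det g=\tr(g^{-1})^h\det g$ holds on the whole monodromy group of $W$. The constituents of $W$ under $H$ are $V^\circ$ and $h-n$ trivial ones. We conclude that
\[
(\tr g+h-n)^h=(\tr g^{-1}+h-n)^h
\]
for $g$ in an open subgroup of $\SL_n(\Z_\ell)$. For $g$ near the identity, the two bases are close to $h$ and their ratio is an $h$th root of unity. Hence $\tr g=\tr g^{-1}$. For $g=\mathrm{diag}(a,a,a^{-2},1,\dots,1)$ this says that $(a-1)^3(a+1)=0$, which fails for $a\ne1$ close to $1$.
\end{proof}

\begin{rmk}\label{rmk:taf}
The set $\Sigma$ in Theorem~\ref{thm:A} cannot in general have density greater than $1/2$. Consider a Shimura stack of type $U(1,n-1)$ over $\O_L[1/N]$, where $L$ is imaginary quadratic. For each prime $p=u\bar u$ that splits in $L$ and does not divide $N$, a summand of the $p$-divisible group of the universal abelian scheme has Lubin--Tate points of height $n$ over $u$ \cite{BL}. This summand has dimension $n-1$ over $\bar u$. For $n\ge3$ one must remove the fiber over $\bar u$ to make it one-dimensional, and the resulting stack is not balanced at $p$. This is how topological automorphic forms escape Theorem~B.
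\end{rmk}

\section{Weights and canonical lifts}

In this section we prove Theorem~B. Throughout, $G$ is a one-dimensional $p$-divisible group over a stack $X$ which is balanced at $p$. We keep the cover $U$ and the branches from the previous section.

For $y\in X(\Qb)$, the stalk $V_y$ is a Galois representation of any sufficiently large number field. We regard two such representations as the same if they agree after a finite extension. For an embedding $\tau\colon\Qb\to\Qb_p$, we call $y$ \emph{$\tau$-integral} if $\tau(y)$ extends to a $\Zb_p$-point. Our conventions on $\tau$-weights and purity are in Appendix~\ref{app}.

\subsection{The weight of a point}

Call $y$ \emph{admissible} if, for every $\tau$, the representation $V_y$ is de Rham at $\tau$ with $\tau$-weights $(1,0,\dots,0)$.

\begin{lem}\label{lem:adm}
If a connected component of $X_{\Qb}$ has an $\iota$-integral point, then all of its algebraic points are admissible.
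\end{lem}

\begin{proof}
Fix $\tau$. Since $X$ is balanced, the component has a $\tau$-integral point, and the condition at $\tau$ holds there by Theorem~\ref{a:ht}(1). By Theorem~\ref{a:ht}(3) it propagates along branches. Any two points of the component are joined by a chain of branches whose images meet.
\end{proof}

\begin{defn}
An admissible point $y$ \emph{has weight} $w(y)=w$ if, over some number field, $V_y\otimes\Qb_p$ has a subquotient that is pure of weight $w$ and has $1$ among its $\iota$-weights.
\end{defn}

The weight is unique if it exists. Indeed, over a common number field, any two such subquotients share the one constituent that has the $\iota$-weight $1$. The weight depends only on the representation $V_y$.

\begin{prop}\label{prop:weight}
Let $Z$ be a branch whose points are admissible.
\begin{enumerate}
\item If one point of $Z(\Qb)$ has weight $w$, then all do.
\item If $Z$ passes through a Lubin--Tate point of height $n\ge2$, then its points have weight $1/h$ or $2/h$ for some integer $h\ge n$.
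\end{enumerate}
\end{prop}

\begin{proof}
Let $\bM$ be the Zariski closure of the image of $\pi_1(Z_K)$ acting on the semisimplification of $V\otimes\Qb_p$. Replacing $Z$ by a finite \'etale cover and enlarging $K$, we may assume that the reductive group $\bM$ is connected. Let $W_1,\dots,W_r$ be the constituents, listed with multiplicity.

By Theorem~\ref{a:kl}, a power of $\det W_i$ is a character of $\Gal_K$. So the $\tau$-weight $e_\tau(W_i)$ of $\det W_{i,y}$ does not depend on $y$. By admissibility, for each $\tau$ one of the numbers $e_\tau(W_i)$ is $1$ and the others are $0$, and $W_{i,y}$ has $\tau$-weights $(e_\tau(W_i),0,\dots,0)$. Let $W$ be the constituent with $e_\iota(W)=1$, and let $h$ be its rank. The existence and value of $w(y)$ depend only on $W_y$.

We claim that $W$ is geometrically irreducible or geometrically scalar. By Theorem~\ref{a:ht}(2), the Lie algebra of $\bM$ over $\C_p$ contains an element acting on $W$ with eigenvalues $(1,0,\dots,0)$. Suppose that the image of $\bM$ in $\GL(W)$ had two or more simple factors. Then $W$ would be a tensor product of two representations of dimension at least two, and the eigenvalues would have the form $a_i+b_j$. But $a_1+b_1=1$ and $a_1+b_2=a_2+b_1=0$ force $a_2+b_2=-1$. So there is at most one simple factor. The Zariski closure of the geometric monodromy on $W$ is normal in the image of $\bM$, so it contains the derived group or is central. This proves the claim.

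If $W$ is geometrically scalar, its geometric monodromy is finite, since that of $\det W$ is. Then $W$ becomes constant on a finite cover, so $W_y$ is independent of $y$ and (1) follows.

Suppose that $W$ is geometrically irreducible. The character of $\Gal_K$ given by a power of $\det W$ is de Rham at all places over $p$. By Theorem~\ref{a:hecke}, each $\det W_y$ is pure of weight
\[
e=e_\iota(W)+e_{\bar\iota}(W)\in\{1,2\}.
\]
The sheaf $W$ spreads out, because $V$ does, and by Proposition~\ref{a:spec} it remains geometrically irreducible modulo almost all primes of $K$. By Theorem~\ref{a:laf}, the Frobenius eigenvalues at a closed point of such a reduction all have the same absolute value. A given point $y$ is integral at almost all primes. So $W_y$ is pure of weight $e/h$, and $w(y)=e/h$ for every $y$. This completes the proof of (1).

For (2), apply Lemma~\ref{lem:mono}, extending $F$ so that $z$ lifts to our cover. Exactly one $W_i$ has $V^\circ\otimes\Qb_p$ as a $\Gal_F$-constituent, and $\Gal_F$ acts unipotently on the others. By Lemma~\ref{lem:mono}(3), the characters of $\Gal_K$ given by powers of their determinants are trivial on an open subgroup of inertia at $\iota$. So the others have $e_\iota=0$, and $W$ is the one containing $V^\circ$. Hence $h\ge n$, and $W$ is not geometrically scalar by Lemma~\ref{lem:mono}(2). The previous paragraph gives $w(y)=e/h$.
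\end{proof}

\subsection{Iterating the cooperation}\label{sec:lift}

A point of characteristic $p$ is \emph{ordinary} if the connected part of $G$ has height one there. This is an open condition on $X_{\F_p}$.

\begin{prop}\label{prop:lift}
Suppose that $G$ has a power cooperation. Let $y_0\in U(\Qb)$ be an $\iota$-integral point of $U$ with ordinary reduction. Then there are $\iota$-integral points $y_1,y_2,\dots$ and $y_\infty$ in $U(\Qb)$ such that
\begin{enumerate}
\item $V_{y_j}\cong V_{y_0}$ for all finite $j$;
\item $y_j\to y_\infty$ in $U(\C_p)$;
\item over some number field, $V_{y_\infty}$ has a one-dimensional subrepresentation of $\iota$-weight $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $O$ be the ring of integers of $\C_p$, and fix a primitive $p$th root of unity $\zeta\in O$ and generators $f_1,\dots,f_m$ of $A$. For $x\in U(\Fb_p)$, let $R_x$ be the completed local ring of $U_{W(\Fb_p)}$ at $x$, and let $D(x)\subset U(O)$ be the set of points reducing to $x$. It is complete for the metric
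\[
\delta(y,y')=\max_i|f_i(y)-f_i(y')|<1,
\]
and $|g(y)-g(y')|\le\delta(y,y')$ for all $g\in R_x$.

\emph{Step 1: a lift of Frobenius.} Let $x$ be ordinary, and fix an isomorphism of the connected part of $G$ over $R_x$ with $\mu_{p^\infty}$. Then $\zeta$ defines a point of $G[p]$ over $R_x\otimes\Z[\zeta]$. Let $R_x'$ be the largest quotient over which this point lies in $Y$. By (P1) we have only divided by $p$-power torsion, so each $y\in D(x)$ defines a map $R_x'\to O$. By (P2) we have $R_x'/(1-\zeta)=R_x/p$, and $\varphi\colon\Spec R_x'\to X$ is Frobenius modulo $1-\zeta$. As $U\to X$ is \'etale and $R'_x$ is complete, $\varphi$ lifts to a ring map $A\to R_x'$ that is congruent to $f\mapsto f^p$ modulo $1-\zeta$. We obtain a map $\Phi\colon D(x)\to D(\Fr x)$ satisfying
\begin{equation}\label{eq:contract}
\delta(\Phi y,\Phi y')\le\max\big(\delta(y,y')^p,\ |1-\zeta|\,\delta(y,y')\big).
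\end{equation}

Now let $x$ be the reduction of $y_0$, and let $k\ge1$ satisfy $\Fr^kx=x$. Performing this construction at $x,\Fr x,\dots,\Fr^{k-1}x$ gives a self-map $\Phi^k$ of $D(x)$. Put $y_j=\Phi^{kj}(y_0)$. By \eqref{eq:contract}, the distances $\delta(y_j,y_{j+1})$ decrease geometrically. So the sequence converges to a fixed point $y_\infty$ of $\Phi^k$. The same inequality shows that $y_\infty$ is the only fixed point in $D(x)$.

\emph{Step 2: algebraicity.} Consider $Y_U=U\times_{X,\pi}Y\times_{\varphi,X}U$. It is an affine scheme of finite type, \'etale over $U\times_XY$, and quasi-finite over the first copy of $U$. Each step $y\mapsto\Phi y$ comes from an $O$-point of $Y_U$. If $y$ is algebraic, then so is this point, and hence so is $\Phi y$. In that case $\psi$ gives an isomorphism $V_y\cong V_{\Phi y}$ over a number field. This proves (1).

Let $P\subset Y_U^k$ be the scheme of closed chains of length $k$, in which the target of each entry is the source of the next. The orbit of $y_\infty$ defines a point $\eta\in P(O)$. Let $\eta'\in P(\C_p)$ be sufficiently close to $\eta$. Then $\eta'$ is an $O$-point with the same reduction. Its $p$-torsion points reduce to zero, so they lie in $\mu_p$, and being close to $\zeta$ they equal $\zeta$. An $O$-point of $Y_U$ is determined by its reduction and its image in $U\times_XY$. So $\eta'$ is an orbit of $\Phi$, and $\eta'=\eta$ by uniqueness of the fixed point. Since $P(\Qb)$ is dense in $P(\C_p)$, the isolated point $\eta$ is algebraic. This proves (2), with $y_\infty\in U(\Qb)$.

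\emph{Step 3: the splitting.} Composing $\psi$ around the chain $\eta$ gives an endomorphism $\gamma$ of $T_{y_\infty}$. It commutes with the Galois group of a number field over which $\eta$ is defined. At each step, $\psi$ is a homomorphism of $p$-divisible groups over $O$, so it preserves the rank one Tate module $T^\circ$ of the connected part. On $\C_p$-points its kernel is $\mu_p$. Hence it has cokernel of order $p$ on $T^\circ$ and is an isomorphism on $T/T^\circ$. So $\gamma$ has exactly one eigenvalue that is not a unit, counted with multiplicity, and the eigenline is $T^\circ[1/p]$. This line is therefore stable under the global Galois group. It has $\iota$-weight $1$ by Theorem~\ref{a:ht}(1).
\end{proof}

\subsection{The height bound}

Together with Lemma~\ref{lem:top}, the next result gives Theorem~B.

\begin{thm}\label{thm:B}
Let $G$ be a one-dimensional $p$-divisible group with a power cooperation, over a stack $X$ which is balanced at $p$. Then $G$ has no Lubin--Tate point of height $n\ge3$.
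\end{thm}

\begin{proof}
Suppose that a branch $Z$ passes through such a point. We first find a point $y_0$ in the image of $Z(\Qb)$ which is $\iota$-integral with ordinary reduction. Let $\mathcal{Z}\subset U_{\O_K}$ be the closure of the image of $Z$, which is flat over $\O_K$. The normalization of $\Lambda$ in $F$ maps to $\mathcal{Z}$, and the universal deformation has height one at the generic point of $\Lambda/p$. So the fiber of $\mathcal{Z}$ at the place $\iota$ has an ordinary point, and hence an ordinary closed point. By flatness this lifts to a $\Zb_p$-point, and we take $y_0$ to be a nearby algebraic point.

By Lemma~\ref{lem:adm} and Proposition~\ref{prop:weight}(2), the point $y_0$ has a weight, and
\[
0<w(y_0)\le 2/3.
\]
Let $y_j$ and $y_\infty$ be as in Proposition~\ref{prop:lift}. They are admissible by Lemma~\ref{lem:adm}, and $w(y_j)=w(y_0)$ for finite $j$. Some irreducible component of $U_{\Qb}$ contains $y_j$ for infinitely many $j$. Being closed, it also contains $y_\infty$. Applying Proposition~\ref{prop:weight}(1) to the corresponding branch gives $w(y_\infty)=w(y_0)$.

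On the other hand, $V_{y_\infty}$ contains a character of $\iota$-weight $1$. By admissibility this character is de Rham at all places over $p$, so by Theorem~\ref{a:hecke} it is pure of integer weight. Thus $w(y_\infty)\in\Z$, a contradiction.
\end{proof}

\section{Elliptic cohomology at height two}

In this section we prove Theorem~C. We show that the cooperation gives \'etale correspondences, and then identify the resulting arithmetic group.

\begin{thm}\label{thm:C}
Let $X$ be a separated scheme of finite type over $\Z$ which is balanced at $p$, with $\dim X_\Q=1$. Let $G$ be a one-dimensional $p$-divisible group of height two over $X$ with a power cooperation. Let $Z$ be the normalization of a component of $X_{\Qb}$ through a Lubin--Tate point of height two. Then there is a finite \'etale cover $Z'\to Z$, defined over a number field, on which $V\cong V_pE$ for a non-isotrivial elliptic curve $E$, or $V\oplus V\cong V_pE$ for a non-isotrivial abelian surface $E$ with quaternionic multiplication.
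\end{thm}

\begin{proof}
\emph{Step 1: \'etale correspondences.} Let $\mathcal{C}$ be the finite set of normalized components of $X_{\Qb}$ whose geometric monodromy contains an open subgroup of $\SL_2(\Z_p)$. It contains $Z$ by Lemma~\ref{lem:mono}, and its members are hyperbolic curves. By Theorem~\ref{a:kl}, the geometric monodromy $M(C)$ of such a curve $C$ is a compact open subgroup of the group of $g\in\GL_2(\Q_p)$ whose determinant is a root of unity. Fix a Haar measure on that group. It is invariant under conjugation by $\GL_2(\Q_p)$, so
\[
c(C)=|\chi(C)|\cdot\vol M(C)
\]
depends only on $C$ and $V$.

Let $C\in\mathcal{C}$, and let $C_1$ be a component of $C\times_XY$. It is a finite \'etale cover of $C$ of degree $[M(C):M(C_1)]$, so $c(C_1)=c(C)$. Since $\varphi^*V\cong\pi^*V$, the map $\varphi$ is nonconstant on $C_1$ and factors through a curve $C_2\in\mathcal{C}$. We call $C_2$ a \emph{successor} of $C$. Let $\nu$ be the degree of $C_1\to C_2$. Then $[M(C_2):M(C_1)]\le\nu$. By the Riemann--Hurwitz formula, $|\chi(C_1)|\ge\nu|\chi(C_2)|$, with equality only if the map is finite \'etale. Hence $c(C_2)\le c(C)$, with equality only if $C_1\to C_2$ is finite \'etale.

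Among $Z$ and its iterated successors, choose $Z_0$ with $c(Z_0)$ minimal. All the correspondences obtained by iterating from $Z_0$ are then finite \'etale on both sides. A finite \'etale cover of $Z$ maps nontrivially to $Z_0$, compatibly with $V$, so it suffices to prove the conclusion for $Z_0$. The points of $Z$ are admissible by Lemma~\ref{lem:adm}, since the Lubin--Tate point gives an $\iota$-integral point as in the proof of Theorem~\ref{thm:B}. By Theorem~\ref{a:ht}(3), so are the points of $Z_0$.

\emph{Step 2: the commensurator.} Write $Z_0(\C)=\Delta\backslash\HH$, where $\HH$ is the upper half plane. Trivialize $V$ over $\HH$, and let $\rho\colon\Delta\to\PGL_2(\Q_p)$ be the projective monodromy. Let $\Gamma$ be the commensurator of the graph of $\rho$ in $\PSL_2(\R)\times\PGL_2(\Q_p)$. Every finite index subgroup of $\Delta$ has Zariski dense image, so $\Gamma$ projects injectively to $\PSL_2(\R)$. We view $\Gamma$ as a subgroup of the commensurator of $\Delta$, and $\rho$ as defined on $\Gamma$.

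We claim that $\rho(\Gamma)$ is unbounded. Choose lattices $T=T_0\subset T_1\subset\cdots$ in $\Q_p^2$ with $T_m/T_0$ cyclic of order $p^m$. Apply $\varphi$ successively to generators of the groups $T_{m+1}/T_m$. By Step 1 we obtain uniformizations $\HH\to C^{(m)}$ of curves $C^{(m)}\in\mathcal{C}$, with trivializations of $V$ under which the Tate module is $T_m$. The graphs of their projective monodromy representations are all commensurable. As $\mathcal{C}$ is finite, there is an $m$ such that $C^{(m')}=C^{(m)}$ for infinitely many $m'>m$. The two uniformizations and trivializations then differ by a pair $(g,g')\in\PSL_2(\R)\times\GL_2(\Q_p)$ with $g'T_m=T_{m'}$. This pair defines an element of $\Gamma$ which moves a vertex of the Bruhat--Tits tree, independent of $m'$, a distance $m'-m$. This proves the claim.

The closure of $\rho(\Delta)$ is open, so its fixed set in the tree is bounded. A bounded subgroup containing $\rho(\Delta)$ fixes a point of this set. Hence there is a $\gamma\in\Gamma$ such that $\Gamma_1=\langle\Delta,\gamma\rangle$ has unbounded image, and in particular $[\Gamma_1:\Delta]=\infty$. By Theorem~\ref{a:mar}(1), $\Delta$ is arithmetic and $\Gamma_1\subset\bH(L)$, where $\bH=\PGL_1(B)$ for a quaternion algebra $B$ over a totally real field $L$.

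\emph{Step 3: the representation.} Let $S$ be the set of finite places at which $\Gamma_1$ is unbounded. It is finite because $\Gamma_1$ is finitely generated, and nonempty because $[\Gamma_1:\Delta]=\infty$. Choose an $S$-arithmetic group $\Gamma_S\supset\Gamma_1$. We recall the standard argument that $\Gamma_1$ has finite index in it; compare \cite{LuZ}. By strong approximation, the closure $Q$ of $\Gamma_1$ in $\prod_{v\in S}\bH(L_v)$ is open. It meets each factor in an open subgroup with unbounded normalizer. Such a subgroup is noncompact and so contains $\PSL_2(L_v)$. Thus $Q$ has finite index. For a compact open $Q_0\subset Q$ we have $\Gamma_S\cap Q=(\Gamma_S\cap Q_0)\Gamma_1$, and $\Gamma_S\cap Q_0$ is commensurable with $\Delta$. So $[\Gamma_S:\Gamma_1]<\infty$. By Theorem~\ref{a:mar}(2), $\rho|_{\Gamma_1}$ is induced by an embedding $\sigma\colon L\to\Q_p$ which splits $B$.

Consequently a finite \'etale cover $Z'$ of $Z_0$ is also a finite \'etale cover of a component of a Shimura curve for $\bH$. Over $\C$, the projectivization of $V$ on $Z'$ is the standard $\PGL_2(\Q_p)$-local system attached to $\sigma$. Finite \'etale covers and isomorphisms of hyperbolic curves descend to $\Qb$, so these maps are defined over a number field, where we use the canonical model. The identification of projective local systems is also defined over that field, because the geometric monodromy has trivial centralizer.

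\emph{Step 4: the field is $\Q$.} The reflex field of the Shimura curve is $L$, embedded in $\Qb\subset\C$ by the real place that splits $B$. Consider the adjoint of the standard local system at a special point. By the reciprocity law defining the canonical model \cite[\S2.2]{De2}, its $\tau$-weights are $(1,0,-1)$ if $\tau|_L=\sigma$, and are all zero otherwise. But the points of $Z_0$ are admissible, so the weights are $(1,0,-1)$ for every $\tau$. Hence $\sigma$ is the only embedding of $L$ in $\Qb_p$, and $L=\Q$.

After passing to a further cover, $Z'$ therefore carries the pullback $E$ of a universal elliptic curve or of a universal abelian surface with multiplication by $B$. Its Tate module is $V'$ or $V'\oplus V'$, where $V'$ has the same projectivization as $V$. So $V\cong V'\otimes\epsilon$ for a character $\epsilon$. By Theorem~\ref{a:kl}, a power of $\epsilon$ is a Galois character of a number field. All its $\tau$-weights vanish, because $\epsilon^2=\det V/\det V'$. By Theorem~\ref{a:hecke}, $\epsilon$ has finite order, and a last finite \'etale cover makes it trivial.
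\end{proof}

\appendix

\section{A review of arithmetic local systems}\label{app}

\subsection{Reduction modulo primes}

Let $Z$ be a smooth, geometrically connected, quasi-projective variety over a number field $K$, with a map to a scheme $U$ of finite type over $\Z$. For suitable $N$, both extend to a smooth scheme $\mathcal{Z}$ over $\O_K[1/N]$ which is the complement of a relative normal crossings divisor in a smooth projective scheme. We say that $Z$ has \emph{good reduction} at the primes not dividing $N$. The following is a consequence of Abhyankar's lemma and the specialization theorem for tame fundamental groups \cite[Exp.~XIII]{SGA1}.

\begin{prop}\label{a:spec}
Let $W$ be a lisse $\Qb_\ell$-sheaf on $\mathcal{Z}[1/\ell]$, and let $\mathfrak{q}\nmid N\ell$. The restriction of $W$ to the fiber at $\mathfrak{q}$ is tame, and it has the same geometric monodromy as the restriction to $Z$.
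\end{prop}

In the next statement, a twist is a tensor product with a character of the Weil group of the ground field. See \cite[Th\'eor\`eme~VII.6]{Laf}, \cite[Th\'eor\`eme~9.8]{De1}, and the account in \cite[Theorem~2.1 and \S4]{EK}.

\begin{thm}[Lafforgue, Deligne]\label{a:laf}
Let $Z$ be a smooth connected variety over a finite field of characteristic $q\ne\ell$.
\begin{enumerate}
\item Every irreducible lisse $\Qb_\ell$-sheaf has a twist whose determinant has finite order. The Frobenius eigenvalues of this twist are algebraic, and all their complex absolute values are $1$.
\item Let $Z$ be a curve, and let $W$ be irreducible with determinant of finite order. The coefficients of its Frobenius characteristic polynomials generate a number field. For $\ell_0\ne q$ and any field isomorphism $\Qb_\ell\cong\Qb_{\ell_0}$, there is an irreducible $\Qb_{\ell_0}$-sheaf with the corresponding characteristic polynomials. This \emph{companion} is tame if $W$ is.
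\item On a curve, there are finitely many irreducible tame $\Qb_\ell$-sheaves of given rank, up to twist.
\end{enumerate}
\end{thm}

\begin{thm}[Katz--Lang \cite{KL}]\label{a:kl}
Let $Z$ be a smooth geometrically connected variety over a number field $K$. The image of $\pi_1(Z_{\Qb})$ in $\pi_1(Z)^{\mathrm{ab}}$ is finite. So every character of $\pi_1(Z)$ has a power that factors through $\Gal_K$.
\end{thm}

\subsection{Hodge--Tate weights}

An embedding $\tau\colon\Qb\to\Qb_p$ determines a decomposition group in $\Gal_K$. If a $\Qb_p$-representation $W$ of $\Gal_K$ is de Rham there, its \emph{$\tau$-weights} are the eigenvalues of the Sen operator on $W\otimes_{\Qb_p}\C_p$. They do not change under finite extension of $K$. The cyclotomic character has $\tau$-weight $1$.

\begin{thm}\label{a:ht}
\leavevmode
\begin{enumerate}
\item \textup{(Tate \cite{Ta}, Fontaine \cite{Fo}.)} The Tate module of a one-dimensional $p$-divisible group over the integers of a finite extension of $\Q_p$ is de Rham, with weights $(1,0,\dots,0)$.
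\item \textup{(Sen \cite{Sen}.)} The Sen operator of a Hodge--Tate representation lies in the $\C_p$-span of the Lie algebra of the image of Galois.
\item \textup{(Liu--Zhu \cite[Theorem~1.3]{LZ}.)} If a $\Q_p$-local system on a geometrically connected variety over a finite extension of $\Q_p$ is de Rham at one closed point, then it is de Rham at every closed point, with the same weights.
\end{enumerate}
\end{thm}

Fix a field isomorphism $\Qb_p\cong\C$, and write $\bar\tau$ for the complex conjugate of $\tau$. A representation of $\Gal_K$ is \emph{pure of weight $w\in\R$} if, at almost all primes $\mathfrak{q}$, it is unramified and the eigenvalues of arithmetic Frobenius have absolute value $(N\mathfrak{q})^{w/2}$. For the following, see \cite[Chapters~II and III]{Se1}.

\begin{thm}\label{a:hecke}
Let $\chi\colon\Gal_K\to\Qb_p^\times$ be de Rham at all places over $p$, with $\tau$-weights $n_\tau\in\Z$. Then $\chi$ comes from an algebraic Hecke character. It is pure of weight $n_\tau+n_{\bar\tau}$, for any $\tau$, and it has finite order if all $n_\tau$ vanish.
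\end{thm}

\subsection{Arithmetic groups}

\begin{thm}[Margulis {\cite[Chapters~VIII and IX]{Mar}}]\label{a:mar}
\leavevmode
\begin{enumerate}
\item Let $\Delta\subset\PSL_2(\R)$ be a lattice of infinite index in its commensurator. Then $\Delta$ is an arithmetic subgroup of $\bH=\PGL_1(B)$, where $B$ is a quaternion algebra over a totally real field $L$ that splits at exactly one real place. Its commensurator lies in $\bH(L)$.
\item For such $B$, let $S$ be a nonempty finite set of finite places at which $B$ splits. Every homomorphism with Zariski dense image from an $S$-arithmetic subgroup of $\bH(L)$ to $\PGL_2(\Q_p)$ is induced by an embedding $L\to\Q_p$ and an isomorphism $\bH_{\Q_p}\cong\PGL_2$.
\end{enumerate}
\end{thm}

\end{document}
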